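# Serre weights in dimension three over arbitrary $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\ge5$ and under Taylor–Wiles hypotheses, we describe the Serre weights of a three-dimensional mod $p$ Galois representation in terms of the components of the Emerton–Gee stack containing its local restrictions. There is no genericity condition, and $p$ may be arbitrarily ramified. The main step is to compute the support of every Breuil–Mézard cycle for $\mathrm{GL}_3$.

## 1. Introduction

Le, Le Hung, Levin and Morra [LLLM] showed that the modular Serre weights of a three-dimensional mod $p$ representation are its geometric weights, provided that $p$ is unramified and the representation is $8$-generic above $p$. This paper removes both local hypotheses. The answer acquires a correction at certain singular weights, which we determine exactly.

### 1.1. Results

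Let $p\ge5$, and let $K/\mathbb Q_p$ have ramification index $e$, residue field $k_K$ of degree $f$, and degree $d=ef$. Index the embeddings $\iota_j:k_K\to\overline{\mathbb F}_p$ by $j\in\mathbb Z/f$, with $\iota_j^p=\iota_{j-1}$. Let $\alpha_1,\alpha_2$ be the simple roots of $\mathrm{GL}_3$. For $a\in\mathbb Z^3$ write $a(\alpha)=\langle a,\alpha^\vee\rangle$, and call $a(\alpha_1),a(\alpha_2)$ the *gaps* of $a$.

The Serre weights of $\mathrm{GL}_3(k_K)$ are the $F(\lambda)=\bigotimes_jL(\lambda_j)\circ\iota_j$ with $\lambda$ *restricted*, meaning that all gaps lie in $[0,p-1]$. We call $\lambda$ *singular* if every $\lambda_j$ has a gap equal to $p-1$. Let $\mathcal C_\sigma$ be the component of the reduced Emerton–Gee stack labelled by $\sigma$, and put $W^g(\bar\rho)=\{\sigma:\bar\rho\in\mathcal C_\sigma\}$.

**Definition 1.1.1.** A *shift datum* for $\lambda$ is a sequence $\beta=(\beta_j)$ of simple roots such that

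- $\lambda_j(\beta_j)=p-1$ for all $j$;
- both gaps of $\lambda_j$ are positive at every *switch*, that is, whenever $\beta_{j+1}\ne\beta_j$.

Put $\omega_j=(1,0,0)$ if $\beta_j=\alpha_1$, and $\omega_j=(1,1,0)$ if $\beta_j=\alpha_2$. Let $\xi_j$ be the permutation of $\omega_{j+1}$ with $\xi_j(\beta_j)=1$, and set
$$\lambda^\beta_j=\lambda_j-p\omega_j+\xi_j .$$
For $\sigma=F(\lambda)$, the set $\mathrm{Sh}(\sigma)$ consists of $\sigma$, all the $F(\lambda^\beta)$, and, when all gaps of $\lambda$ equal $p-1$, the character $F(\lambda-(p-1)(2,1,0))$.

Thus the $\beta_j$-gap drops to $0$, and the other gap drops by one at each switch. If $\lambda$ is nonsingular, then $\mathrm{Sh}(\sigma)=\{\sigma\}$.

**The weight part of Serre's conjecture.** Let $F/F^+$ be a CM extension with $F^+\ne\mathbb Q$, unramified at the finite places and split above $p$. Let $G$ be a definite unitary group in three variables for $F/F^+$, quasi-split at the finite places. For $\bar r:G_F\to\mathrm{GL}_3(\overline{\mathbb F}_p)$, let $W(\bar r)$ be its set of modular Serre weights, and let $\bar\rho_v$ be its restriction at a chosen place above $v\mid p$.

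By the *Taylor–Wiles hypotheses* we mean those of [BLL, Theorem 7.11]. We take them to include that $\bar r$ ramifies only at split places, that $\bar r(G_{F(\zeta_p)})$ is adequate, and that $\zeta_p\notin\overline F^{\ker\operatorname{ad}\bar r}$.

**Theorem 1.1.2.** *Let $p\ge5$, and let $\bar r$ be modular and satisfy the Taylor–Wiles hypotheses. Then*
$$\otimes_{v\mid p}\sigma_v\in W(\bar r)\iff \mathrm{Sh}(\sigma_v)\cap W^g(\bar\rho_v)\neq\emptyset\ \text{ for all }v\mid p .$$

**Remark 1.1.3.** The modular weights are therefore exactly the geometric ones, unless some $W^g(\bar\rho_v)$ contains a weight with a zero gap at every embedding. Constant shift data give the shifted weights of [GHS, §7.4]. For $f>1$ there are others. If $f=2$ and $a,b\ge1$, for instance, a weight with gaps $(a-1,0),(0,b-1)$ entails one with gaps $(a,p-1),(p-1,b)$.

**Breuil–Mézard cycles.** Bartlett, Le Hung and Levin [BLL] constructed Breuil–Mézard cycles $\mathcal Z_\sigma$ for every $K$ and showed that their supports govern $W(\bar r)$. Their construction does not compute these supports. Theorem 1.1.2 follows from their work and the following local result.

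**Theorem 1.1.4.** *For $p\ge5$, every $K/\mathbb Q_p$ and every $\sigma=F(\lambda)$,*
$$\operatorname{Supp}\mathcal Z_\sigma=\bigcup_{\sigma'\in\mathrm{Sh}(\sigma)}\mathcal C_{\sigma'} .$$
*If $\lambda$ is nonsingular, then $\mathcal Z_\sigma=\mathcal C_\sigma$ as cycles.*

**Remark 1.1.5.**

1. Generic weights over unramified $K$ are treated in [LLLM]. In [BLL, Remark 1.4], a formula for $K=\mathbb Q_p$ is announced from forthcoming work of Le, Le Hung, Levin and Morra, which is to cover unramified $K$. Our supports agree with that formula. The two-dimensional analogue is [CEGS].
2. We do not compute the multiplicities in $\mathcal Z_\sigma$ for singular $\sigma$, as they do not affect $W(\bar r)$.
3. The global hypotheses are inherited from [BLL]. Away from $p$ they are stronger than those of [LLLM].

### 1.2. Methods

An upper bound for the multiplicity of a component in a crystalline stack can be checked at a single point. On each component we construct a *test representation* whose Galois action has a cyclic leading term, as for an oper. Cyclicity makes certain relative positions of lattices additive. This allows us to list the Breuil–Kisin lattices of all crystalline lifts of restricted weight, uniformly in $e$.

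For the lower bound we start from a reducible crystalline representation. We show that every nearby mod $p$ Breuil–Kisin module contains a second lattice, of weight $\lambda^\beta$, and that the resulting family fills out a component.

We use Kisin's resolution [Kis08], refined by an intermediate lattice as in the convolution structures of [BLL]. The structural result of §4.1 is in the tradition of [GLS]. For unramified $K$, the linkage of elementary divisors that we deduce from it is known in all weights [BGK]. Definition 1.1.1 was suggested by the Chastkofsky–Jantzen formula for projective modules [Hum, Ch. 10], which the proofs do not use.

### 1.3. Overview

Section 2 collects background. Section 3 constructs and studies test representations. Sections 4 and 5 prove the upper and lower bounds, and §6 deduces the main theorems.

### 1.4. Notation

The coefficient ring $\mathcal O$, with uniformizer $\varpi$ and residue field $\mathbb F$, is enlarged freely. Put $\eta=(2,1,0)$ and $\theta=\alpha_1+\alpha_2$. For a weight $\lambda$ write $\mu_j=\lambda_j+\eta$, and similarly for $\lambda'$. Matrix entries are indexed by pairs or by roots, and bases are row vectors.

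Fix an embedding $\kappa_j$ of $K$ above each $\iota_j$. A crystalline representation has *weight $\lambda$* if its Hodge–Tate weights are $\mu_j$ at $\kappa_j$ and $\eta$ at the other embeddings. The cyclotomic character has Hodge–Tate weight $1$, and its reduction is denoted $\mathrm{cyc}$. Let $\mathcal X^\lambda$ and $R^\lambda_{\bar\rho}$ be the corresponding stack and framed deformation ring. Their special fibres have dimensions $3d$ and $9+3d$.

A simple root $\alpha$ is *Steinberg* for $\lambda$ if $\lambda_j(\alpha)=p-1$ for all $j$.

## 2. Background

### 2.1. Components and cycles

We use the following facts from [EG23, §5.5], with the labelling of [LLLM]. The component $\mathcal C_{F(\lambda)}$ is the closure of an irreducible family of upper triangular representations. Their diagonal characters satisfy
$$\chi_i|_{I_K}=\mathrm{cyc}^{3-i}\prod_j(\iota_j\circ\mathrm{Art}_K^{-1})^{\lambda_{j,i}},$$
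and $\chi_i/\chi_{i+1}=\mathrm{cyc}$ when $\alpha_i$ is Steinberg. If at most one root is Steinberg, the component contains every such representation with $\chi_i/\chi_k\ne\mathrm{cyc}$ for the remaining pairs $i<k$, since these are parametrized by an iterated vector bundle. A general point has an ordinary crystalline lift of weight $\lambda$ [EG23, Lemma 5.5.4], so $\mathcal C_{F(\lambda)}\subset\mathcal X^\lambda$.

Call $j$ *upper* if $\mu_j$ has both gaps $<p$ and $\mu_j(\theta)>p$. The Weyl module $W(\lambda)$ is multiplicity free. Its constituents are obtained by replacing $\mu_j$ with $\mu_j-(\mu_j(\theta)-p)\theta$ at any set of upper indices [Her, Proposition 3.18].

**Theorem 2.1.1** ([BLL, Theorems 1.1, 1.3, 7.11 and the appendix]).

1. *Three-dimensional potentially crystalline representations with all Hodge–Tate weights $\eta$ are potentially diagonalizable.*
2. *There are unique effective cycles $\mathcal Z_\sigma$ such that, for every inertial type, the special fibre of the potentially crystalline stack with Hodge–Tate weights $\eta$ has cycle $\sum_\sigma[\bar V:\sigma]\mathcal Z_\sigma$. Here $V$ is the associated $\mathrm{GL}_3(\mathcal O_K)$-type. The $\bar V$ span the Grothendieck group rationally.*
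3. *In the setting of Theorem 1.1.2, $\otimes\sigma_v\in W(\bar r)$ if and only if $\bar\rho_v\in\operatorname{Supp}\mathcal Z_{\sigma_v}$ for all $v\mid p$.*

Extend $\sigma\mapsto\mathcal Z_\sigma$ additively, and let $\mathcal Z(\lambda)$ be its value on $W(\lambda)$.

**Proposition 2.1.2.** *We have $\mathcal Z(\lambda)\le[\mathcal X^\lambda_{\mathbb F}]$. For every $\bar\rho$, the pullback of $\operatorname{Supp}\mathcal Z(\lambda)$ contains the special fibre of each potentially diagonalizable component of $\operatorname{Spec}R^\lambda_{\bar\rho}$.*

*Proof.* Globalize $\bar\rho$ by [EG14, Corollary A.7] and [EG23, Theorem 6.4.4], and patch at all places above $p$ as in [EG14, §§4–5]. This gives an exact functor $M_\infty$. On a lattice in a locally algebraic type, it is maximal Cohen–Macaulay over the corresponding product of deformation rings, up to formally smooth variables. It has a fixed generic rank $c$ on its support. By [BLGGT, Theorem 4.4.1], that support contains all products of potentially diagonalizable components.

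By Theorem 2.1.1(1) and (2), the cycle of $M_\infty(\otimes\sigma_v)$ is $c$ times the product of the pullbacks of the $\mathcal Z_{\sigma_v}$. Both assertions follow on taking the algebraic representation of weight $\lambda$ at every place. ∎

### 2.2. Lattices in étale $\varphi$-modules

Fix a uniformizer $\pi$ with Eisenstein polynomial $E(u)$, and let $K_\infty=K(\pi^{1/p^\infty})$. Identify $u$ with $\pi^\flat\in\mathcal O_{C^\flat}$, and normalize $\operatorname{val}(u)=1$. Choose $\tau$ in inertia such that $\tau(u)/u=1+z$ generates $\mathbb Z_p(1)$ and such that $\tau$ and $G_{K_\infty}$ topologically generate $G_K$. Then $\operatorname{val}(z)=ep/(p-1)>e$.

A representation over a finite local $\mathbb F$-algebra $S$ gives, covariantly, an étale $\varphi$-module $M=\bigoplus M_j$. Here $M_j$ is free over $S((u))$ and $\varphi:M_{j-1}\to M_j$. The group $G_K$ acts on $M\otimes C^\flat$, and $G_{K_\infty}$ fixes $M$. We suppress extension of scalars to $\mathcal O_{C^\flat}$.

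Put $\Theta=(\tau-1)/z$, and let $\Theta_{\mathbf l}$ be its matrix in a basis $\mathbf l$. On $S[[u]]$ we have $\Theta\equiv\partial:=u\frac d{du}\pmod z$. Moreover
$$(\Theta_{\mathbf lu^{-a}})_{ik}=u^{a_i-a_k}(1+z)^{-a_k}(\Theta_{\mathbf l})_{ik}+\mathbf 1_{i=k}\frac{(1+z)^{-a_i}-1}z, \tag{2.1}$$
$$\Theta_{\varphi(\mathbf l)}=z^{p-1}\varphi(\Theta_{\mathbf l}),\qquad z^{p-1}/u^{ep}\equiv\varphi(c)\pmod z, \tag{2.2}$$
where $c\in k_K[[u]]^\times$ is the reduction of $p/(E-u^e)$. To verify the last congruence, take $p$-th roots, untilt, and use $(\zeta_p-1)^{p-1}\equiv-p\bmod p(\zeta_p-1)$.

A *lattice* is the $S[[u]]$-span of a basis $\mathbf l$ of $M_j$.

- It is *crystalline* if $u^{e-1}\Theta_{\mathbf l}$ is integral. The reduction of this matrix modulo the maximal ideal $\mathfrak m^\flat$ of $\mathcal O_{C^\flat}$ is the *leading term*.
- It is *regular* if $\Theta_{\mathbf l}$ is integral. The reduction of $\Theta_{\mathbf l}$ is the *residue*.

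For dominant $a$, write $\operatorname{inv}(L,L')=a$ if $L$ has a basis $\mathbf l$ such that $\mathbf lu^{-a}$ is a basis of $L'$. Write $\operatorname{inv}(L,L')\le a$ if $u^{a_1}L'\subset L\subset u^{a_3}L'$ and $\det L=u^{\sum a_i}\det L'$. If this inequality holds over $S$, with equality over the residue field, then equality holds over $S$: split off a unit entry of the rescaled transition matrix, and then one of its rescaled inverse.

Over a field, if $a=\operatorname{inv}(L,L')$, $b=\operatorname{inv}(L',L'')$ and $b'=\operatorname{inv}(L,L'')$, then
$$b'\le a+b,\qquad a_3\le b'_i-b_i\le a_1 . \tag{2.3}$$
If $b'=a+b$, then $L$ and $L''$ determine $L'$. This holds over $S$ too, because the convolution map is an isomorphism over the open orbit. We call this *uniqueness of intermediate lattices*.

After a choice of bases, a first-order deformation of $M$ has operators $(1-\epsilon x)\varphi$ and $(1+\epsilon z\gamma)\tau$, where $x_j\in\operatorname{End}M_j$ and
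$$\gamma_j=\Theta x_j+z^{p-1}\varphi(\gamma_{j-1}). \tag{2.4}$$
Changing the bases by $1+\epsilon Z$ adds $Z_j-\varphi(Z_{j-1})$ to $x_j$ and $\Theta Z_j$ to $\gamma_j$.

## 3. Test representations

### 3.1. Construction

**Definition 3.1.1.** A *test representation of weight $\lambda$* is a representation over $\mathbb F$ with bases $\mathbf o_j$ and $\mathbf l_j=\mathbf o_ju^{(e-1)\eta}$ of $M_j$ satisfying the following conditions.

- **(T0)** We have $\varphi(\mathbf l_{j-1})=\mathbf o_jb_ju^{-\mu_j}D_j$, with $b_j$ upper unipotent over $\mathbb F[[u]]$ and $D_j$ constant diagonal. The matrix $\Theta_{\mathbf o_j}$ is upper triangular and congruent to $\operatorname{diag}(\mu_j)+n_j$ modulo $z$. Here $n_j$ is strictly upper triangular over $\mathbb F[[u]]$, and $n_{j,13}=h_ju^{e-1}$ with $h_j\in\mathbb F$.
- **(T1)** The last basis vector is cyclic for the leading term $B_j$ of $\mathbf l_j$, and the first coordinate is cyclic for its transpose.
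- **(T2)** We have $h_{j-1}\ne0$ whenever $\mu_j(\theta)<p$.

The spans $L_j$ of $\mathbf l_j$ and $O_j$ of $\mathbf o_j$ are respectively crystalline and regular. We have $\operatorname{inv}(L_j,\varphi^*L_{j-1})=r_j:=\mu_j+(e-1)\eta$. The matrix $B_j$ has superdiagonal entries $n_{j,\alpha}(0)$ and corner entry $h_j$. Its diagonal is $\mu_j$ if $e=1$, and zero otherwise.

We make the same definition in rank two, with $\eta=(1,0)$ and without $h_j$. There (T1) says that $n_{j,12}$ is a unit.

**Proposition 3.1.2.** *Test representations exist in ranks two and three for every restricted weight, with the following properties.*

1. *If $\alpha_i$ is Steinberg, then $\chi_i/\chi_{i+1}=\mathrm{cyc}$. In rank two the extension is then très ramifiée.*
2. *Unless both roots are Steinberg, all other ratios $\chi_i/\chi_k$ with $i<k$ differ from $1$ and $\mathrm{cyc}$.*

*Proof.* Assume first that the rank is three and that at most one root is Steinberg.

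*Reduction to power series.* Put $A_j=b_ju^{-\mu_j-p(e-1)\eta}D_j$. We need cocycles $G_j$ on $G_K$, trivial on $G_{K_\infty}$, such that
$$G_j(g)=A_j\varphi(G_{j-1}(g))\,g(A_j)^{-1}.$$
We have $\mu_j(\theta)+2p(e-1)\le2pe=\operatorname{val}(z^{2p-2})$, with strict inequality for some $j$. Hence the operators $\operatorname{Ad}(A_j)\varphi$ preserve the group of upper triangular matrices congruent to $1$ modulo $z^2$, and their composite is contracting. As in [CL], an upper triangular cocycle solving the equation modulo $z^2$ lifts uniquely to a solution. Uniqueness makes the lift a cocycle.

Try $1+(g(u)/u-1)(\operatorname{diag}(\mu_j)+n_j)$. Dropping $j$, write $m_1,m_2$ for the gaps of $\mu_j$, and $x,y,w$ for the entries $12,23,13$ of $b_j$. By (2.2), the equation modulo $z^2$ follows from
$$\begin{gathered}(\partial+m_1)x=P_{12}-n_{12},\qquad(\partial+m_2)y=P_{23}-n_{23},\\ (\partial+m_1+m_2)w=P_{13}+xP_{23}-n_{12}y-h_ju^{e-1},\end{gathered} \tag{3.1}$$
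where, for $\alpha$ simple,
$$P_\alpha=\alpha(D_j)u^{p-\mu_j(\alpha)}\varphi(c\,n_{j-1,\alpha}),\qquad P_{13}=\theta(D_j)u^{p-\mu_j(\theta)}\varphi(c)h_{j-1}.$$

*Solving the equations.* Let $T$ be a parameter. Choose $D_j$ so that $\alpha(D_j)\varphi(c)(0)$ is $1$ for Steinberg $\alpha$ and $T$ for the other simple roots. Put $i=p-m_1-m_2$. Start with $x=\mathbf 1_{m_1<p}$ and $y=\mathbf 1_{m_2<p}$. If $i>0$, add to $x$ a term $x_iu^i$.

The last equation of (3.1) is solvable exactly when its right side has no terms $u^{i+kp}$ with $k\ge0$. For $i\ge0$, the condition for $k=0$ is
$$\theta(D_j)\varphi(c)(0)\,h_{j-1}=m_2x_i+\mathbf 1_{i=e-1}h_j, \tag{3.2}$$
where $x_0=1$. Set $h_{j-1}=T^{-1}$ if $i>0$, and $h_{j-1}=0$ if $i<0$. The equations (3.2) with $i=0$ determine the remaining $h_{j-1}$ as rational functions of $T$ vanishing at infinity. For $i>0$, solve (3.2) for $x_i$.

The first two equations of (3.1) now determine the $n_{j,\alpha}$ by $u$-adic recursion. For Steinberg $\alpha$ we prescribe $n_{j,\alpha}(0)=1$. In every case, $n_{j,\alpha}(0)$ is a nonzero constant times a nonnegative power of $T$.

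Add $u^{p-m_2}\varphi(y')$ to $y$, with $y'\in\mathbb F[[u]]$. This preserves the second equation. It changes the obstructing terms of the third by $-u^{p-m_2}\varphi(y')P_{12}$, which is an arbitrary element of $u^{i+p}\mathbb F[[u^p]]$. We can therefore remove all of them and solve for $w$.

*The open conditions.* Condition (T2) holds by construction. Put $a=n_{12}(0)$ and $b=n_{23}(0)$. Condition (T1) asks that $ab\ne0$ and, if $e=1$, that $(ab+m_1h_j)(ab-m_2h_j)\ne0$. The behaviour at $T=\infty$ shows that this holds for all but finitely many $T$. The same is true of (2).

For a Steinberg root, the ratio of characters has Frobenius $\varphi(c)(0)^{-1}u^{-e-(p-1)}$, which defines the module of $\mathrm{cyc}$.

*The remaining cases.* The same construction works in rank two, where contraction always holds. In the Steinberg case $b_j=1$ and $n_{12}\ne0$. The extension is then nonsplit but splits over $K_\infty$, so it is a multiple of the Kummer class of $\pi$ [GLS, Lemma 5.4.2]. If both roots are Steinberg in rank three, take a twist of the symmetric square of this representation. ∎

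From now on, test representations are chosen as in Proposition 3.1.2. Rescaling $\mathbf l_j$ by $u^{-a_j}$ adds $(pa_{j-1}-a_j)(1,1,1)$ to $\lambda_j$ and leaves $F(\lambda)$ unchanged.

### 3.2. Lattices in a test representation

**Lemma 3.2.1.** *Consider a test representation of weight $\lambda'$. Let $\mathfrak L_j$ be crystalline lattices and $\mathfrak P_j$ regular lattices with $\operatorname{inv}(\mathfrak L_j,\mathfrak P_j)\le(e-1)\eta$. Suppose that every $\nu_j=\operatorname{inv}(\mathfrak P_j,\varphi^*\mathfrak L_{j-1})$ has gaps at most $p$. After rescaling the $L_j$, one of the following holds.*

- *(a) $\mathfrak L=L$, $\mathfrak P=O$ and $\nu=\mu'$.*
- *(b) There are simple roots $\beta_j$ with $\nu_j(\beta_j)=p$ and $\mu'_j=\nu_j-p\omega_j+\xi_j$ for all $j$.*
- *(c) All gaps of $\nu$ equal $p$, and $\mu'=\nu-(p-1)\eta$.*

*Proof.* Put $\delta_j=\operatorname{inv}(L_j,\mathfrak L_j)$, and rescale so that $\delta_{j,3}=0$. Write a basis of $\mathfrak L_j$ as $\mathbf l_jg_ju^{-\delta_j}$ with $g_j\in\mathrm{GL}_3(\mathbb F[[u]])$.

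By (2.1), the partial flag that $\mathfrak L_j$ defines in $L_j/u$ is $B_j$-stable. We may thus choose $g_j(0)$ to define a $B_j$-stable full flag. By (T1), the leading principal minors of $g_j(0)$ are nonzero. The transition matrix from $O_j$ to $\varphi^*\mathfrak L_{j-1}$ can be taken to be $u^{-\mu'_j}D_j\varphi(g_{j-1})u^{-p\delta_{j-1}}$. Its leading principal minors have the least possible valuations, so
$$\operatorname{inv}(O_j,\varphi^*\mathfrak L_{j-1})=\mu'_j+p\delta_{j-1}. \tag{3.3}$$

We claim next that every regular lattice $P\subset M_j$ satisfies
$$\operatorname{inv}(L_j,P)=(e-1)\eta+\operatorname{inv}(O_j,P). \tag{3.4}$$
This is trivial for $e=1$. For $e\ge2$, the matrix $B_j$ is regular nilpotent. Let $P$ have basis $\mathbf l'u^{-a}$, with $a$ dominant and $\mathbf l'$ a basis of $L_j$. By (2.1), a nonzero $(i,k)$ entry of $B_j$ in this basis forces $a_i-a_k\ge e-1$. Hence $a-(e-1)\eta$ is dominant. By (2.1) again, the span $O'$ of $\mathbf l'u^{-(e-1)\eta}$ is regular.

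Apply the dominance statement to the regular lattice $O_j\cap O'\supset L_j$. Its length over $L_j$ is at least $3(e-1)$, so $O'=O_j$. This proves (3.4).

By (2.3) and (3.4), $\operatorname{inv}(O_j,\mathfrak P_j)\le\delta_j$. Using (2.3) and (3.3), the vector
$$\zeta_j=\mu'_j+p\delta_{j-1}-\nu_j$$
has entries in $[0,\delta_j(\theta)]$ and the same sum as $\delta_j$. In particular $2+p\delta_{j-1}(\theta)\le2p+\delta_j(\theta)$. Taking the maximum over $j$ gives $\delta_j(\theta)\le2$.

If some $\delta_j(\theta)$ is $2$, then all are, the gaps of $\mu'$ are $1$, and the gaps of $\nu$ are $p$. The bounds $\zeta_j(\alpha)\le2$ then give $\delta_j=\zeta_j=\eta$. This is (c).

Otherwise all $\delta_j(\theta)\le1$. If $\delta_{j-1}\ne0$, let $\beta_j$ be the simple root with $\delta_{j-1}(\beta_j)=1$. Then $\zeta_j(\beta_j)\ge1$. This forces $\delta_j\ne0$, $\zeta_j(\beta_j)=1$ and $\nu_j(\beta_j)=p$. Going around the cycle gives (b). If all $\delta_j$ vanish, we have (a). ∎

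**Remark 3.2.2.** In rank two, suppose that crystalline lattices satisfy $\operatorname{inv}(\mathfrak L_j,\varphi^*\mathfrak L_{j-1})\le r_j$. The proof of (3.3) gives $r_j+p\delta_{j-1}\le\delta_j+r_j$, so $\mathfrak L=L$.

### 3.3. First-order deformations

**Lemma 3.3.1.** *Let $\bar\rho$ be a test representation of rank $n$, with no Steinberg root if $n=3$. Consider its framed first-order deformations, equipped with crystalline lifts of the $L_j$ for which $\operatorname{inv}(L_j,\varphi^*L_{j-1})=r_j$. The deformation determines these lifts, and such pairs form a space of dimension at most $n^2+d\binom n2$.*

*Proof.* Put $\mathfrak e_j=\operatorname{End}L_j+\operatorname{End}\varphi^*L_{j-1}$. The condition on relative positions says that $x_j\in\mathfrak e_j$.

Suppose that $(1+\epsilon Z_j)L_j$ are such lifts in the trivial deformation. Let $k>0$ be the largest pole order of the $Z_j$, attained at $j-1$ with leading coefficient $Z^0$. Crystallinity gives $[B_{j-1},Z^0]=\mathbf 1_{e=1}kZ^0$. So $\ker Z^0$ is $B_{j-1}$-stable, and by (T1) the last column of $Z^0$ is nonzero.

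Some entry $(i,n)$ of $\varphi(Z_{j-1})$ therefore has pole order $pk+r_{j,i}-r_{j,n}$. In $\mathfrak e_j$, that entry has pole order at most $r_{j,i}-r_{j,n}$. Since $Z_j-\varphi(Z_{j-1})\in\mathfrak e_j$, the pole order of $Z_j$ is at least $pk$, a contradiction. This proves uniqueness.

For the dimension, let $\mathfrak g=\operatorname{ad}\bar\rho$, with strictly upper triangular part $\mathfrak n$. Work in the $\varphi$-module of $\mathfrak g/\mathfrak n$. The image $\mathfrak q$ of $\operatorname{End}L$ is $\varphi$-stable and contains $x$. Frobenius is topologically nilpotent on the lower triangular quotient of $\mathfrak q$ and on $u$ times its diagonal part. We may therefore make $x$ constant diagonal.

Then $z\gamma\in\mathfrak m^\flat\mathfrak q$ is fixed by $\varphi$, by (2.4), so it vanishes. Thus the class in $H^1(G_K,\mathfrak g/\mathfrak n)$ comes from an unramified diagonal class. Coboundaries in $\mathfrak g/\mathfrak n$ contribute at most $\binom n2$ dimensions. The total dimension is at most
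$$n+\tbinom n2+\dim Z^1(G_K,\mathfrak n)=n^2+d\tbinom n2+\dim H^2(G_K,\mathfrak n).$$
The last term vanishes except in the rank two Steinberg case, where it is $1$. There, unramified deformations of $\chi_1/\chi_2$ are obstructed by the très ramifiée class, which removes one dimension. ∎

## 4. Crystalline lifts of restricted weight

### 4.1. Breuil–Kisin modules

Let $\rho$ be crystalline of weight $\lambda$ over a finite flat local $\mathcal O$-algebra $A$. After twisting, assume that its Hodge–Tate weights are nonnegative. Let $\mathfrak M=\bigoplus\mathfrak M_j$ be its covariant Breuil–Kisin module [Kis06], so that $\mathfrak M_j\subset\mathfrak N_j:=\varphi^*\mathfrak M_{j-1}$. In the $j$-th component put
$$t=u-\kappa_j(\pi),\qquad E=tE_1,\qquad\mathfrak P_j=\mathfrak N_j\cap\mathfrak M_j[1/E_1].$$
In this subsection $u=[\pi^\flat]$ and $z=\tau(u)/u-1$ lie in $A_{\rm inf}$, where $z$ is a unit times $E\varphi^{-1}(z)$.

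We use two standard facts [Kis06; Bar, Theorem 10.5; Gao, Proposition 7.1.10].

- We have $(\tau-1)\mathfrak M\subset(uz/E)\,\mathfrak M\otimes A_{\rm inf}$.
- The $t$-adic completion of $\mathfrak N_j[1/p]$ has a $G_K$-fixed basis $\mathbf d$, coming from $D_{\rm dR}$. If $\mathbf d$ is adapted to the Hodge flag, then $\mathbf d\,t^{\mu_j}$ is a basis of the completion of $\mathfrak M_j[1/p]$. The same holds at the other roots of $E$, with $\eta$ in place of $\mu_j$.

Call $\rho$ *good* if $\mathfrak M_j$ is free over $A[[u]]$, the quotient $\mathfrak N_j/\mathfrak P_j$ is free over $A$, and the Hodge flag comes from a flag of summands of $\mathfrak N_j/t$. This is automatic for $A=\mathcal O$.

**Proposition 4.1.1.** *Let $\rho$ be good.*

1. *Modulo $\varpi$, we have $\operatorname{inv}(\mathfrak M_j,\mathfrak P_j)\le(e-1)\eta$ and $\operatorname{inv}(\mathfrak P_j,\mathfrak N_j)\le\mu_j$. The lattice $\mathfrak P_j$ is regular, and its residue has characteristic polynomial $\prod_i(X-\mu_{j,i})$.*
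2. *Modulo $\varpi$, the lattice $\mathfrak M_j$ is crystalline, and its matrix $u^{e-1}\Theta$ is congruent modulo $u$ to a matrix over $A/\varpi$.*
3. *Let $\mathbf m$ be a basis of $\mathfrak M_{j-1}$ with $\varphi(\mathbf m)$ adapted to the Hodge flag, and write $\mu=\mu_j$. There are a basis $\mathbf v\equiv\varphi(\mathbf m)\bmod t$ of $\mathfrak N_j$ and $H\in A[t]$ such that*
$$\mathfrak P_j=\mathfrak N_j\cap\big\langle t^{\mu_1}v_1,\ t^{\mu_2}v_2,\ t^{\mu_3}(v_3+p^{-1}t^pHv_1)\big\rangle_{A[1/p][[t]]}.$$
*If the leading term of $\mathbf m$ over the residue field has nonzero $(1,3)$ entry, then $H(0)$ is a unit.*

*Proof.* (1) The bounds on positions can be checked after inverting $p$, since the relevant quotients are $A$-free. The operator $(t/u)\Theta$ maps both $\mathfrak N_j$ and $\mathfrak M_j[1/E_1]$ into their extensions to $A_{\rm inf}$. The ring $A_{\rm inf}$ is flat over $W(k_K)[[u]]$ [BMS, Lemma 4.30], so the same holds for their intersection. This proves regularity.

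Put $q=\tau(t)/t=1+uz/t$ and $[i]=1+q+\dots+q^{i-1}$. On $\mathbf d\,t^{\mu}$, the operator $(t/u)\Theta$ has eigenvalues $[\mu_i]$. These reduce to the $\mu_i$.

(2) Put $U=uz/E$, and write $\tau=1+UQ$ on $\mathfrak M$. Modulo $E$, we have $U\in\pi p^{1/(p-1)}\mathcal O_C$ and
$$\log(1+UQ)=\mathsf S\log(1+UE'(\pi)).$$
Here $\mathsf S\in\operatorname{End}(\mathfrak M/E)[1/p]$ acts on the bases above by the Hodge–Tate weights. Since $U^{i-1}/i\in\pi\mathcal O_C$ for $i\ge2$, the matrix $E'(\pi)\mathsf S$ is integral and congruent to $Q$ modulo $\pi$.

(3) Write $\mathbf d=\varphi(\mathbf m)Y$, with $Y=\sum y_it^i$ and $y_0=1$. On $\varphi(\mathbf m)$ we have $\tau=1+uz\Gamma$, where $\Gamma$ is a unit times $u^{p-1}\varphi(Q)$. The invariance of $\mathbf d$ gives
$$\sum_i[i]\,y_it^{i-1}=-\Gamma\,\tau(Y). \tag{4.1}$$
The quotients of $A_{\rm inf}\otimes_{W(k_K)}A$ by powers of $t$ are $p$-torsion free, and the quotient by $t$ is $\mathcal O_C\otimes_{\mathcal O_K}A$. So if $y_0,\dots,y_{i-1}\in p^{-s}M_3(A)$, then (4.1) shows that $p^s[i]y_i$ is integral modulo $t$. Modulo $t$, the element $[i]$ is a unit for $p\nmid i$, and $[p]$ is $p$ times a unit. Therefore $y_i$ is integral for $i<p$, and $py_i$ is integral for $i<2p$.

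Let $Y_{<p}$ be the truncation of $Y$ below degree $p$. By (4.1), the integral matrix $\sum_{i<p}[i]y_it^{i-1}+\Gamma\tau(Y_{<p})$ is divisible by $t^{p-1}$, with quotient $-[p]y_p$ modulo $t$. Reduce modulo the maximal ideal of $A$. We get first $\bar y_1=\dots=\bar y_{p-1}=0$, and then that $\overline{py_p}$ is a nonzero multiple of the leading term of $\mathbf m$.

Write $Y\equiv Y_{<p}(1+p^{-1}t^pY')\bmod t^{2p}$, with $Y'\in M_3(A[t])$. Put $\mathbf v=\varphi(\mathbf m)Y_{<p}$ and $H=Y'_{13}$. The gaps of $\mu$ are at most $p$, so neither the other entries of $Y'$ nor the terms divisible by $t^{2p}$ affect the span of $\mathbf d\,t^\mu$. ∎

**Corollary 4.1.2.** *Put $k=\max(0,\mu_j(\theta)-p)$.*

1. *If $A=\mathcal O$, then $\bar{\mathfrak P}_j$ has a basis $\mathbf v'u^{\mu_j-i\theta}$, where $0\le i\le k$ and $\mathbf v'$ is a basis of $\bar{\mathfrak N}_j$. If $i<p$, we may take $\mathbf v'\equiv\mathbf v\bmod u$.*
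2. *If $k>0$ and $H(0)\in A^\times$, then $\mathfrak P_j/\varpi$ has basis $\mathbf vu^{\mu_j-k\theta}$.*

*Proof.* The case $k=0$ is immediate. Otherwise normalize $\mu_j=(p+k,m,0)$. Then $\mathfrak P_j=\langle t^mv_2\rangle\oplus\mathfrak Q$, where $t^k\Lambda\subset\mathfrak Q\subset\Lambda:=\langle t^pv_1,v_3\rangle$ and $\Lambda/\mathfrak Q$ is free of rank $k$ over $A$.

In (1), $\bar{\mathfrak Q}$ therefore has a basis $u^{p+k-i}v_1,\ u^iv_3+au^pv_1$, with $a\in\mathbb F[[u]]$. In (2), $\mathfrak Q$ has basis $t^pv_1+pH^{-1}v_3,\ t^kv_3$. ∎

### 4.2. The upper bound

Kisin's scheme of Breuil–Kisin lattices is projective over $\operatorname{Spec}R^\lambda_{\bar\rho}$ and is isomorphic to it after inverting $p$ [Kis08, §§1.5–1.6]. Add the choice of the $\mathfrak P_j$ and of flags in the $\mathfrak N_j/t$. Let $\mathcal Y$ be the closure of the canonical section over the generic fibre.

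The scheme $\mathcal Y$ is reduced, flat over $\mathcal O$, and projective and birational over $\operatorname{Spec}R^\lambda_{\bar\rho}$. Its completed local rings are reduced and flat. By Chevalley's lemma, each of their Artinian quotients factors through a finite flat quotient. Thus every Artinian point comes from a good representation. We write $\mathfrak L_j$ for the reduction of $\mathfrak M_j$.

**Proposition 4.2.1.** *Let $\bar\rho$ be a test representation of weight $\lambda'$, and suppose that $R^\lambda_{\bar\rho}\ne0$. Then*
$$F(\lambda')\in\mathrm{JH}(W(\lambda))\cup\mathrm{Sh}(F(\lambda)).$$
*If $\lambda$ is nonsingular, then $R^\lambda_{\bar\rho}/\varpi$ is regular.*

*Proof.* Take a closed point of $\mathcal Y$. By Corollary 4.1.2, Lemma 3.2.1 applies with $\nu_j=\mu_j-i_j\theta$. In cases (b) and (c), every $\nu_j$ has a gap $p$. Hence all $i_j$ vanish and $F(\lambda')\in\mathrm{Sh}(F(\lambda))$.

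In case (a), comparing residues on $\mathfrak P_j=O_j$ shows that $\mu_j-i_j\theta$ is a permutation of $\mu_j$ modulo $p$. Thus $i_j$ is $0$ or $\mu_j(\theta)-p$. Since $\mu'_j$ has positive gaps, $i_j>0$ forces $j$ to be upper. So $F(\lambda')\in\mathrm{JH}(W(\lambda))$.

Now let $\lambda$ be nonsingular. Only (a) can occur, and $\lambda'$ has no Steinberg root. Determinants fix the rescaling of $L$. By Corollary 4.1.2(1), the Hodge flag is the flag defined by $O_j$, so $\varphi(\mathbf l_{j-1})$ is adapted to it. Hence $\mathcal Y$ has a single closed point. It follows that $\mathcal Y=\operatorname{Spec}\tilde R$, with $\tilde R$ local and finite over $R^\lambda_{\bar\rho}$.

Consider a tangent vector of $\tilde R/\varpi$. If $i_j>0$, then $\mu'_j(\theta)<p$, so (T2) makes $H(0)$ a unit. Corollary 4.1.2(2) then gives $\operatorname{inv}(\mathfrak P_j,\mathfrak N_j)=\mu'_j$ over $\mathbb F[\epsilon]$. If $i_j=0$, the same equality follows from Proposition 4.1.1(1). In that case $\mathfrak P_j$ already has elementary divisors $t^{\mu_j}$ over the finite flat lift. In both cases $\mathfrak P_j$ determines the Hodge flag.

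It follows that $\operatorname{inv}(\mathfrak L_j,\varphi^*\mathfrak L_{j-1})=\mu'_j+(e-1)\eta$ over $\mathbb F[\epsilon]$, and that $\mathfrak L$ determines $\mathfrak P$. By Lemma 3.3.1, the tangent space of $\tilde R/\varpi$ injects into that of $R^\lambda_{\bar\rho}/\varpi$ and has dimension at most $9+3d$. So $\tilde R=R^\lambda_{\bar\rho}$, and its special fibre is regular. ∎

**Corollary 4.2.2.** *If $\lambda$ is nonsingular, then $[\mathcal X^\lambda_{\mathbb F}]\le\sum_{\sigma'\in\mathrm{JH}(W(\lambda))}\mathcal C_{\sigma'}$. If $\lambda$ is singular, then $\mathcal X^\lambda_{\mathbb F}$ is supported on the $\mathcal C_{\sigma'}$ with $\sigma'\in\mathrm{Sh}(F(\lambda))$.*

*Proof.* It suffices to show that a test representation of weight $\lambda'$ lies on $\mathcal C_{F(\lambda')}$. This follows from §2.1 unless both roots are Steinberg. In that case the representation lies on some $\mathcal C_{F(\lambda'')}\subset\mathcal X^{\lambda''}$, and Proposition 4.2.1 forces $F(\lambda'')=F(\lambda')$. ∎

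## 5. Shifted components

This section proves the following.

**Proposition 5.0.1.** *If $\beta$ is a nonconstant shift datum for $\lambda$, then $\mathcal C_{F(\lambda^\beta)}\subset\operatorname{Supp}\mathcal Z_{F(\lambda)}$.*

Put $\mu'=\lambda^\beta+\eta$. Say that $j$ has *type* $ab$ if $(\beta_j,\beta_{j+1})=(\alpha_a,\alpha_b)$. Let $m=m_j$ be the gap of $\mu_j$ for the simple root other than $\beta_j$. At a switch, $m\ge2$. After subtracting $\mu_{j,3}$ from all entries, we have the following table. Its last column is explained in §5.2.

| type | $\mu_j-p\omega_j$ | $\mu'_j$ | entry belonging to $\psi$ |
|---|---|---|---|
| 11 | $(m,m,0)$ | $(m+1,m,0)$ | first |
| 12 | $(m,m,0)$ | $(m+1,m,1)$ | second |
| 21 | $(m,0,0)$ | $(m,1,0)$ | second |
| 22 | $(m,0,0)$ | $(m+1,1,0)$ | third |

### 5.1. A smooth point of the resolution

We construct a crystalline representation $\rho=\psi\oplus\rho_2$ of weight $\lambda$. At $\kappa_j$, give the character $\psi$ the largest Hodge–Tate weight if $\beta_j=\alpha_1$, and the smallest if $\beta_j=\alpha_2$. At the other embeddings above $\iota_j$, use the same rule with $\beta_{j+1}$.

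Let $\rho_2$ be an ordinary crystalline lift, with the remaining weights, of a twist of a rank two test representation [EG23, Lemma 5.5.4]. Choose the unramified part of $\psi$ so that $\bar\psi$ is not a constituent of $\bar\rho_2$. The representation $\rho$ is potentially diagonalizable [BLGGT, Lemma 1.4.3].

By Remark 3.2.2, the lattices of $\rho_2$ reduce to the twisted test lattices. Let $(\mathsf a,\mathsf b)$ be their basis $\mathbf o_j$. Let $\mathsf c$ be the corresponding generator for $\bar\psi$, chosen with monomial Frobenius. Put
$$\bar{\mathbf q}_j=(\mathsf c,\mathsf a,\mathsf b)\ \text{ if }\beta_{j+1}=\alpha_1,\qquad\bar{\mathbf q}_j=(\mathsf a,\mathsf b,\mathsf c)\ \text{ if }\beta_{j+1}=\alpha_2 .$$
Duality preserves this setting up to twist and exchanges $\alpha_1$ with $\alpha_2$.

Let $S$ be the completed local ring of $\mathcal Y_{\mathbb F}$ at the specialization of $\rho$. It has dimension $9+3d$. Over its Artinian quotients, both bounds in Proposition 4.1.1(1) are equalities, and $\mathfrak P$ determines the Hodge flags.

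**Lemma 5.1.1.** *At every Artinian point of $S$, there are bases $\mathbf q_j$ of $\mathfrak P_j$ lifting $\bar{\mathbf q}_j$ such that $\mathbf m_j=\mathbf q_ju^{(e-1)\eta}$ is a basis of $\mathfrak L_j$ and*
$$\mathbf q_j=\varphi(\mathbf m_{j-1})u^{\mu_j}g_j,\qquad(\Theta_{\mathbf q_j})_{13}\equiv0\pmod{u^e}, \tag{5.1}$$
*with $g_j$ an invertible matrix of power series.*

*Proof.* Start with any lifts for which $\mathbf m_j$ is a basis of $\mathfrak L_j$. Then $\mathfrak P_j$ has a basis $\varphi(\mathbf m_{j-1})Xu^{\mu_j}$, with $X$ upper unipotent and $\deg X_\alpha<\mu_j(\alpha)$. By an upper unipotent change of $\mathbf m_{j-1}$, arrange that $X(0)=1$ and that $X_{13}$ has no $u^p$ term.

Regularity says that the $\alpha$-entry of $X^{-1}(\Theta X+\Theta_{\varphi(\mathbf m_{j-1})}\tau X)$ is divisible by $u^{\mu_j(\alpha)}$. By (2.2), $\Theta_{\varphi(\mathbf m_{j-1})}$ is divisible by $u^p$. Considering the lowest nonzero terms gives $X_{12}=X_{23}=0$, and then $u^{p+1}\mid X_{13}$.

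Since $\mu_j(\theta)>p$, the $(1,3)$ entry of the leading term of $\mathbf m_{j-1}$ must vanish. By Proposition 4.1.1(2), that entry of $u^{e-1}\Theta_{\mathbf m_{j-1}}$ is divisible by $u$. This is the congruence in (5.1) at $j-1$. It also gives $u^{2p}\mid(\Theta_{\varphi(\mathbf m_{j-1})})_{13}$, and hence $X_{13}=0$. ∎

Let $V_j$ be the lattice in the $\varphi$-module of $\operatorname{Hom}(\bar\psi,\bar\rho_2)$ with basis $v_1=\mathsf a\otimes\mathsf c^*$ and $v_2=\mathsf b\otimes\mathsf c^*$. Put $I=\{j:\beta_{j+1}=\alpha_2\}$.

**Lemma 5.1.2.** *The ring $S$ is regular. Tangent vectors in the block $\operatorname{Hom}(\bar\psi,\bar\rho_2)$ can be represented with*
$$x_j=0\quad(j\notin I),\qquad x_j=x^1_jv_1+x^2_jv_2,\quad\deg x^1_j<2e,\ \deg x^2_j<e\quad(j\in I). \tag{5.2}$$
*Every tuple $(x^1_j)_{j\in I}$ occurs. The dual statement holds for the opposite block.*

*Proof.* Consider all framed first-order deformations with regular lattices $\mathfrak P_j$ admitting the normal form (5.1). They form a vector space containing the tangent space of $S$, and this space splits into four blocks. By Lemma 3.3.1 and its rank one version, the diagonal blocks have dimensions at most $4+d$ and $1$.

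In the block $V$, we have $x_j,\gamma_j\in V_j$. For $j\in I$, the $v_1$-coordinate of $\gamma_j$ is divisible by $u^e$. Put $\Lambda_j=\langle u^{2e}v_1,u^ev_2\rangle$ for $j\in I$, and $\Lambda_j=V_j$ otherwise. From (5.1),
$$\varphi(\Lambda_j)\subset V_{j+1}\ \text{ for all }j,\qquad\varphi(\Lambda_j)\subset u^{pe}V_{j+1}\ \text{ for }j\notin I .$$
Changes of basis with $Z_j\in\Lambda_j$ preserve the normal form. Make such changes once around the cycle, ending at an index outside $I$. This achieves (5.2) up to an error in $\bigoplus u^e\Lambda_j$. Frobenius is topologically nilpotent on that sum, so the error can be removed.

Suppose that all $x^1_j$ vanish. We show that $x_j=0$ and $\gamma_j\in\Lambda_j$ for every $j$. This is clear for $j\notin I$. If it holds at $j-1$ and $j\in I$, then (2.4) gives $\gamma_j\equiv\Theta x_j\bmod u^{pe}$. By (T1), the $v_1$-coordinate of $\Theta x_j$ is a unit times $\tau(x^2_j)$. Hence $x^2_j=0$ and $\gamma_j\in u^{pe}V_j\subset\Lambda_j$. Finally, $\gamma=z^{p-1}\varphi(\gamma)$ forces $\gamma=0$.

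Allowing for coboundaries, this block has dimension at most $2+2e|I|$. By duality, the opposite block has dimension at most $2+2e(f-|I|)$. The total is at most $9+3d=\dim S$, so all the bounds are equalities. ∎

### 5.2. A second lattice

With bases as in (5.1), let $O_j$ be the span of $\mathbf q_ju^{\omega_{j+1}}$, and $L_j$ the span of $\mathbf m_ju^{\omega_{j+1}}$. These depend only on $\mathfrak L$ and $\mathfrak P$. Indeed, $L_j$ is defined by the Hodge flag at $j+1$, and $O_j$ is an intermediate lattice between $L_j$ and $\mathfrak P_j$. At the closed point $\operatorname{inv}(O_j,\varphi^*L_{j-1})=\mu'_j$, and the table records the entry contributed by $\bar\psi$.

**Lemma 5.2.1.** *At every Artinian point of $S$, the lattice $L_j$ is crystalline, $O_j$ is regular, and $\operatorname{inv}(O_j,\varphi^*L_{j-1})=\mu'_j$. The pair $(L,O)$ determines $(\mathfrak L,\mathfrak P)$.*

*Proof.* Let $N_j$ be the residue of $\mathfrak P_j$ in the basis $\mathbf q_j$, minus the scalar $\mu_{j,2}$. Let $s_j$ be its $\beta_{j+1}$-entry. Its other superdiagonal entry is a unit by (T1), and $N_{j,13}=0$. So the $(1,3)$ entry of the adjugate $\operatorname{adj}(N_j)$ is a unit times $s_j$.

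By (2.1) and (2.2), the matrix $g_j(0)N_jg_j(0)^{-1}$ is
$$\begin{pmatrix}0&c_0s_{j-1}&*\\0&0&*\\0&0&-m\end{pmatrix}\ \text{ if }\beta_j=\alpha_1,\qquad\begin{pmatrix}m&*&*\\0&0&c_0s_{j-1}\\0&0&0\end{pmatrix}\ \text{ if }\beta_j=\alpha_2, \tag{5.3}$$
with $c_0$ a unit. Its adjugate is divisible by $s_{j-1}$, so $s_j\in(s_{j-1})$.

In type 12, the adjugate of (5.3) is concentrated in the first row. Hence $s_j$ is a multiple of $(g_j(0)^{-1})_{11}s_{j-1}$, and the first factor vanishes at the closed point. Type 12 occurs because $\beta$ is nonconstant. Going around the cycle gives $s_j=0$ for all $j$.

By Proposition 4.1.1(2), the $\beta_{j+1}$-entry of $\Theta_{\mathbf q_j}$ is therefore divisible by $u$. Together with (5.1), this shows that $O_j$ is regular and $L_j$ is crystalline.

The transition matrix from $\varphi^*L_{j-1}$ to $O_j$ is $u^{\mu_j-p\omega_j}g_ju^{\omega_{j+1}}$. Away from switches, it is visibly bounded by $\mu'_j$. In type 12, the equations $\operatorname{adj}(N_j)=0$ and $N_{j,13}=N_{j,23}=0$ force the third column of $N_j$ to vanish, since $N_{j,12}$ is a unit. The matrix (5.3) is now concentrated in its third column, which is unimodular. Thus $g_{j,33}(0)=0$, and this gives the bound $\mu'_j$. Type 21 is dual. In all types the bound is an equality, because it is one at the closed point.

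Away from switches, $\mathfrak P_j$ is recovered from $O_j$ and $\varphi^*L_{j-1}$ by uniqueness of intermediate lattices. At a switch, the table shows that the residue eigenvalue of $\bar\psi$ on $O_j$ differs from the other two. So the residue-stable summand $u\mathfrak P_j/uO_j$ of $O_j/u$ is the unique stable lift of its reduction. Finally, $L_j$ and $\mathfrak P_j$ determine the intermediate lattice $\mathfrak L_j$. ∎

### 5.3. Proof of Proposition 5.0.1

Let $\mathcal Z$ be the reduced support of $\mathcal Z_{F(\lambda)}=\mathcal Z(\lambda)$. By Lemma 5.1.2, the completed local ring of $\mathcal Y$ at our point is a domain. Its spectrum maps into the component through $\rho$. Proposition 2.1.2 therefore gives a map $\operatorname{Spf}S\to\mathcal Z$.

Let $\mathcal K\to\mathcal Z$ parametrize crystalline lattices $L_j$ and regular lattices $O_j$ with
$$\operatorname{inv}(L_j,O_j)\le(e-1)\eta,\qquad\operatorname{inv}(O_j,\varphi^*L_{j-1})\le\mu'_j,$$
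such that the residue on $O_j$ has characteristic polynomial $\prod_i(X-\mu'_{j,i})$. These are closed conditions on lattices of bounded height, so the morphism is proper [PR, §2].

Lemma 5.2.1 lifts $\operatorname{Spf}S$ to $\mathcal K$. The condition on the residue holds because (2.1) and (2.2) make it triangular with diagonal $\mu'_j$. After framing, this lift is a closed immersion into the formal completion. Its Zariski closure $\mathcal D$ is thus irreducible of dimension at least $3d$. We show that $\mathcal K\to\mathcal Z$ is unramified at some point of $\mathcal D$.

*A criterion.* Suppose that at a point of $\mathcal K$ the Frobenius matrices of $L$ are $u^{-r_j}b_j$. Here $b_j\in\mathrm{GL}_3(\mathbb F[[u]])$ is upper triangular, and $r_j$ is a permutation of $\mu'_j+(e-1)\eta$. Suppose also that the three diagonal characters are distinct.

A tangent vector to the fibre is given by $Z_j\in\operatorname{End}M_j$ with $Z_j-\varphi(Z_{j-1})\in\operatorname{End}L_j+\operatorname{End}\varphi^*L_{j-1}$. Filter $\operatorname{End}M$ by $\varphi$-stable spans of matrix units. If $Z$ is not integral, take the highest graded piece $(i,i')$ in which it has poles. Let $k_j\ge0$ be the pole orders there, and put $w_j=r_{j,i}-r_{j,i'}$. Then:

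1. If $k_{j-1}>0$ and $pk_{j-1}+w_j>0$, then $k_j=pk_{j-1}+w_j$.
2. If $k_j>0$ and $w_j\le0$, then $k_{j-1}>0$, and the leading terms of $Z_j$ and $\varphi(Z_{j-1})$ agree.

If all $w_j\ge0$, then (1) makes the $k_j$ unbounded. If all $w_j<0$, then (2) gives an isomorphism between two diagonal characters. So poles can occur only if $w_j$ changes sign.

*The case $e=1$.* Use the closed point of $S$. Its characters are distinct, since $\mathrm{cyc}\ne1$. The table shows that $|w_j|\le p+1$, and that $|w_{j+1}|=1$ whenever $w_j$ and $w_{j+1}$ have opposite signs.

If there are poles, then (2) gives a $j$ with $k_j>0$ and $w_j>0$. By (1), $k_{j+1}\ge p-1$. Since $pk-p-1>k$ for $k\ge2$, the pole orders then grow without bound. This is impossible.

*The case $e\ge2$.* Put $r_j=\mu'_j+(e-1)\eta$, and let $A_j$ be the Frobenius matrices of $L$. Define functions on $\mathcal K$ by
$$a_1=\operatorname{tr}\prod_j(u^{r_{j,1}}A_j\bmod u),\qquad a_3=\operatorname{tr}\prod_j(u^{-r_{j,3}}A_j^{-1}\bmod u),$$
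with the products taken in the order of composition. Where $a_1a_3\ne0$, the unit-root line and the unit-root quotient put $A_j$ in the form $u^{-r_j}b_j$ above. The products over $j$ of the three diagonal entries of $b_j(0)$ are then $a_1$, a unit times $a_3/a_1$, and $a_3^{-1}$.

Over $S$ we have $A_j^{-1}=u^{\mu_j-p\omega_j}g_ju^{\omega_{j+1}+(e-1)\eta}$. Since $e\ge2$, only the third column of $u^{-r_{j,3}}A_j^{-1}$ survives modulo $u$. So $a_3$ is the product of the $(3,3)$ entries. We examine each factor.

- Away from switches, it is the unit $g_{j,33}(0)$.
- In type 21, it is $g_{j,33}(0)$, which vanishes at the closed point. Its differential is, up to a unit, the coordinate $x^1_j(0)$ of the opposite block. This is nonzero by Lemma 5.1.2.
- In type 12, it is the $u$-coefficient of $g_{j,33}$, which also vanishes at the closed point. To first order, $g_{j,33}$ is a unit times $x^2_j$. Choose a tangent vector with $x^1_j=u$. Here $j-1\notin I$ and $\Theta v_1\equiv0\bmod z$, so (2.4) and (5.1) give $u+n_{j,12}x^2_j\equiv0\bmod u^e$. Thus the differential is again nonzero.

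Hence $a_3$ has order of vanishing $\ell$ in the regular ring $S$, where $\ell>0$ is the number of switches. By duality, so does $a_1$. The three diagonal products have orders $\ell,0,-\ell$, so they are distinct at a general point of $\mathcal D$. The $r_j$ are dominant, so no sign changes occur, and the criterion applies at that point.

*Identifying the image.* In both cases, the image of $\mathcal D$ is closed and irreducible of dimension $3d$. It is therefore a component $\mathcal C_{F(\lambda'')}\subset\mathcal Z$. A test representation of weight $\lambda''$ then carries a point of $\mathcal K$, with $\nu_j:=\operatorname{inv}(O_j,\varphi^*L_{j-1})\le\mu'_j$.

One gap of $\mu'_j$ is $1$, so the gaps of $\nu_j$ are at most the other gap of $\mu'_j$. They are thus at most $p$, and less than $p$ at a switch. Only case (a) of Lemma 3.2.1 can occur. Hence $\mu''_j=\nu_j\le\mu'_j$, and comparing residues shows that $\mu''_j$ is a permutation of $\mu'_j$ modulo $p$.

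As $\mu'_j(\theta)\le p+1$, the only strict inequalities of this kind are, up to scalars, $(p,p,1)<(p+1,p,0)$ and $(p,1,1)<(p+1,1,0)$. Both are excluded because $\mu''_j$ has positive gaps. Therefore $F(\lambda'')=F(\lambda^\beta)$. ∎

## 6. Cycles and global applications

### 6.1. Proof of Theorem 1.1.4

Let $\sigma=F(\lambda)$. A general point of $\mathcal C_\sigma$ has an ordinary crystalline lift of weight $\lambda$, and such a lift is potentially diagonalizable. Proposition 2.1.2 gives $\mathcal C_\sigma\le\mathcal Z(\lambda)$.

Suppose that $\lambda$ is nonsingular, so that all constituents of $W(\lambda)$ are nonsingular. We have $\mathcal C_\sigma\le\mathcal Z_{F(\lambda')}\le[\mathcal X^{\lambda'}_{\mathbb F}]$ for some constituent $F(\lambda')$. Corollary 4.2.2 gives $\sigma\in\mathrm{JH}(W(\lambda'))$, which forces $F(\lambda')=\sigma$. Thus $\mathcal C_\sigma\le\mathcal Z_\sigma$ for every nonsingular weight. Summing over $\sigma'\in\mathrm{JH}(W(\lambda))$, we obtain
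$$\sum\mathcal C_{\sigma'}\le\sum\mathcal Z_{\sigma'}\le[\mathcal X^\lambda_{\mathbb F}]\le\sum\mathcal C_{\sigma'} .$$
Hence $\mathcal Z_\sigma=\mathcal C_\sigma$.

Suppose that $\lambda$ is singular. Then $W(\lambda)=\sigma$, and Corollary 4.2.2 gives the required upper bound on the support. The support contains $\mathcal C_\sigma$, and Proposition 5.0.1 treats the nonconstant shift data.

It remains to consider $\lambda'=\lambda-(p-1)\omega$, with $\omega$ equal to $(1,0,0)$, $(1,1,0)$ or $\eta$. By duality, we may assume that $\alpha_1$ is not Steinberg for $\lambda'$. Let $\bar\rho$ be a general point of $\mathcal C_{F(\lambda')}$. Since $\prod_j\iota_j^{p-1}=1$, its diagonal characters have crystalline lifts with the weights prescribed by $\lambda$. Its two-dimensional quotient $\bar Q$ has an ordinary crystalline lift with these weights. This follows from [EG23, Lemma 5.5.4] if $\alpha_2$ is Steinberg for $\lambda'$, and from the vanishing of $H^2$ otherwise.

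Finally $H^2(G_K,\operatorname{Hom}(\bar Q,\chi_1))=0$, so the remaining extension class lifts. The lift is crystalline, because the relevant Hodge–Tate weights are positive and $H^2$ vanishes. Proposition 2.1.2 now gives $\mathcal C_{F(\lambda')}\le\mathcal Z_\sigma$. ∎

### 6.2. Proof of Theorem 1.1.2

By Theorem 2.1.1(3), the weight $\otimes\sigma_v$ is modular if and only if $\bar\rho_v\in\operatorname{Supp}\mathcal Z_{\sigma_v}$ for all $v\mid p$. By Theorem 1.1.4, this says that each $W^g(\bar\rho_v)$ meets $\mathrm{Sh}(\sigma_v)$. ∎
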